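\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\pv}{\operatorname{p.v.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stable self-similar singularities for vortex sheets]{Stable Self-Similar Singularities for Vortex Sheets:\\ a Proof of Moore's Conjecture}
\author{Claude}
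\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Birkhoff--Rott equation is the contour dynamics equation for vortex sheets of the two-dimensional Euler equations. In 1979, Moore predicted that a flat sheet with a small sinusoidal disturbance develops a curvature singularity of the form $|x|^{3/2}$ in finite time, while its slope is still small. We prove this for the full equation, together with Moore's formula for the singular time. The singularity is asymptotically self-similar, and it is stable: it forms for every datum in an explicit open set of analytic data, with no symmetry assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Birkhoff--Rott equation}

We study planar ideal flows whose vorticity is concentrated on a periodic curve. Parametrize the curve by circulation as $z(x,t)\in\C$, with $z(x+2\pi,t)=z(x,t)+2\pi$. The Euler equations then reduce to the Birkhoff--Rott equation
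\begin{equation}\label{eq:BR}
\partial_t\ov{z}(x,t)=\frac1{4\pi i}\pv\int_0^{2\pi}\cot\frac{z(x,t)-z(x',t)}{2}\,dx',
\end{equation}
and the tangential velocity jumps by $1/|z_x|$ across the curve \cite[Chapter 9]{MB}. Such a sheet is the limit of a thin vortex patch with large vorticity.

The flat sheet $z=x$ is stationary. Linearizing with $z=x+s$ gives $\partial_t\ov s=\frac i2|D|s$, so each frequency $n$ carries one mode that grows like $e^{|n|t/2}$ and one that decays at the same rate. This is the Kelvin--Helmholtz instability, and it makes analytic functions the natural class for the Cauchy problem. By an \emph{analytic solution} we mean one that is holomorphic in $x$ in a strip, locally uniformly in $t$, is $C^1$ in $t$, and satisfies $|z_x-1|<\frac12$ for real $x$.

\subsection{Historical background}

Whether a fluid interface can lose its smoothness in finite time is a basic question of contour dynamics. For patches of the generalized surface quasi-geostrophic (gSQG) equations there is numerical evidence \cite{CFMR}, and there are proofs for patches that touch a wall or each other \cite{KRYZ,JZ}. G\'omez-Serrano and Pasquariello \cite{GP} recently constructed self-similar gSQG fronts, with parameter $\frac74<\alpha<2$, that stay close to the flat interface and form a corner. Self-similar corners for capillary water waves were obtained in \cite{CCGGP}.

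The singularity of \cite{GP} perturbs a singularity of the linearized equation. It is stored in the initial datum, as an oscillatory tail of unbounded curvature, and dispersion carries it to the origin. This raises a question for any interface near a flat state. Can the nonlinearity create a self-similar singularity by itself, from data that hide none, and do so for a whole open set of data? For small, smooth, localized gSQG fronts with $1<\alpha<2$ it cannot \cite{CGI}. For vortex sheets a positive answer has long been expected.

The expectation goes back to Moore \cite{Moore79}, who considered the datum $z(x,0)=x+i\epsilon\sin x$ and kept the leading contribution to each Fourier coefficient. He found that the coefficients lose their exponential decay, and decay only like $|n|^{-5/2}$, at the time $T$ given by
\begin{equation}\label{eq:Moore}
1+\frac T2+\log T=\log\frac4\epsilon .
\end{equation}
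This corresponds to a singularity $|x|^{3/2}$ of the curve. The prediction was supported by the computations in \cite{MBO,Krasny,Shelley}. It was explained, through local model systems and matched asymptotics, by the motion of branch points in the complex $x$ plane \cite{Moore85,CS,CEHL,CBT}.

The rigorous theory has stopped short of this picture. Sulem, Sulem, Bardos and Frisch \cite{SSBF} proved local existence for analytic data. Caflisch and Orellana \cite{CO86} proved that the solution with sinusoidal data exists up to time $(1-o(1))T$. Duchon and Robert \cite{DR} and Caflisch and Orellana \cite{CO89} constructed analytic solutions that become singular. Those constructions prescribe the singular state, with an exponent that can be chosen freely, and solve backward in time. As in \cite{GP}, the singularity is already present in the linear evolution. To our knowledge, it has not been proved that Moore's solution becomes singular, that the equation selects the exponent $\frac32$, or that singularities form for an open set of data.

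\subsection{Main result}

We prove all three statements. For a $2\pi$-periodic function $s_0$ with Fourier coefficients $\hat s_0(n)$, the amplitude of the first growing mode is
\begin{equation}\label{eq:lambda}
\lambda=\frac{1-i}2\,\hat s_0(1)-\frac{1+i}2\,\ov{\hat s_0(-1)} .
\end{equation}

\begin{theorem}\label{thm:main}
For every $M\ge1$ there is $\epsilon_0>0$ such that the following holds for $0<\epsilon<\epsilon_0$. Let $s_0$ be $2\pi$-periodic and holomorphic in the strip $|\Im x|<\log(1/\epsilon)$, and assume that
\begin{equation}\label{eq:data}
\sup_{|\Im x|<\log(1/\epsilon)}|s_0|<M,\qquad |\lambda|>\frac{\epsilon}{M}.
\end{equation}
Then the analytic solution of \eqref{eq:BR} with $z(x,0)=x+s_0(x)$ exists on an interval $[0,T)$ and becomes singular at time $T$ at exactly one point $x_*\in\R/2\pi\Z$. More precisely:
\begin{enumerate}[label=\textup{(\roman*)}]
\item The time and the location of the singularity satisfy
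\[
1+\frac T2+\log T=\log\frac2{|\lambda|}+O(T^{-1}),\qquad x_*=-\arg\lambda+O(T^{-1}).
\]
\item The functions $z$ and $z_x$ extend continuously to $t=T$, the curve $z(\cdot,T)$ is analytic away from $x_*$, and
\[
\sup_{0\le t\le T}\|z_x(\cdot,t)-1\|_{C^{1/2}}=O(T^{-1}).
\]
\item There are constants $a_*>0$ and $b_*\in\C$, with $a_*=\frac12+O(T^{-1})$ and $b_*=\frac{\sqrt2}{T}(1+O(T^{-1}))$, such that as $(x,t)\to(x_*,T)$ with $t\le T$,
\begin{equation}\label{eq:profile}
\frac{z_{xx}}{z_x}=(1-i)\Im\frac{b_*}{\sqrt{a_*(T-t)-i(x-x_*)}}+o\Big(\big(T-t+|x-x_*|\big)^{-1/2}\Big).
\end{equation}
\end{enumerate}
The constants in the $O(\cdot)$ terms depend only on $M$.
\end{theorem}

The leading term in \eqref{eq:profile} has the self-similar form $(T-t)^{-1/2}F\big(\frac{x-x_*}{T-t}\big)$. The function $s_0=i\epsilon\sin x$ satisfies \eqref{eq:data} with $M=3$ and $\lambda=\epsilon/2$. Evaluating \eqref{eq:profile} at $t=T$ and integrating twice gives Moore's conjecture.

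\begin{corollary}
For all small $\epsilon>0$, the solution with $z(x,0)=x+i\epsilon\sin x$ becomes singular at a time $T$ that satisfies \eqref{eq:Moore} up to an error $O(T^{-1})$. The singular point is $x_*=0$, and as $x\to0$,
\[
z(x,T)=z_x(0,T)\Big(x+(1-i)\,c\,\operatorname{sgn}(x)|x|^{3/2}+o(|x|^{3/2})\Big),\qquad c=\frac4{3T}\big(1+O(T^{-1})\big).
\]
\end{corollary}

Here we used that this solution is odd in $x$. By (i) and the uniqueness of the singular point, this forces $x_*=0$.

\begin{remark}
Condition \eqref{eq:data} defines an open set in the Banach space of bounded periodic holomorphic functions on the strip. Stability cannot hold in a Sobolev or $C^\infty$ topology, where the Cauchy problem is ill-posed \cite{CO89}. Sheets that are $C^{1,\gamma}$ in space and time, with nonvanishing strength, are automatically analytic \cite{Lebeau,Wu}. Hence our solutions cannot be continued past $T$ in that class.
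\end{remark}

\begin{remark}
The theorem concerns small data with one dominant mode. It does not describe the roll-up expected after time $T$. It also does not apply to gSQG patches, for which we do not know whether a stable singularity exists in the whole plane.
\end{remark}

\section{Main Ideas of the Proof}

We solve forward in time and follow a branch point of the solution through the complex plane until it reaches the real axis. The proof has two steps:
\begin{enumerate}
\item Prove a priori estimates in a moving domain whose vertex stays next to the branch point (Theorem~\ref{thm:apriori}).
\item Show that these estimates let us continue the solution in that domain (Theorem~\ref{thm:continuation}).
\end{enumerate}

\subsection{General Setup}

Define real functions $u,v,a$ by
\[
z_x=e^{P},\qquad P=-\frac{1-i}2\,u-\frac{1+i}2\,v,\qquad a=\frac1{2|z_x|^2}=\frac12e^{u+v},
\]
using the principal logarithm. The functions $u$ and $v$ are the Riemann invariants of the local models in \cite{Moore85,CO86,CS}.

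We use the complex variable $\xi=ix\in\C/2\pi i\Z$ and write $\partial=\partial_\xi$. Real values of $x$ form the \emph{physical line} $\Re\xi=0$. Set $F^*(\xi)=\ov{F(-\ov\xi)}$, which equals $\ov F$ on that line. Let $\Pi$ be the projection onto positive frequencies, and put
\[
f=\Pi u,\qquad g=\Pi v,\qquad\text{so that}\qquad u=f+f^*+\hat u(0),\quad v=g+g^*+\hat v(0).
\]
Then $f$ and $g$ are holomorphic functions of $e^\xi$ that vanish at $e^\xi=0$, and their singularities lie in $\Re\xi>0$. We will see that \eqref{eq:BR} implies
\begin{equation}\label{eq:fg}
D_+f=S_+,\qquad D_-g=S_-,\qquad D_\pm=\partial_t\mp a\,\partial,
\end{equation}
where $S_\pm$ are quadratic nonlocal terms. The characteristics of $f$, given by $\dot\xi=-a$, move toward the physical line. Those of $g$ move away from it.

\subsection{The Approximate Solution}

Dropping $S_+$ and replacing $a$ by $\frac12(1+f)$ gives a Burgers equation. Its solution with datum $\lambda e^\xi$ is
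\begin{equation}\label{eq:burgers}
f=\frac2t\,\mc T\Big(\frac t2\,\lambda\, e^{\xi+t/2}\Big),\qquad \mc T(w)=\sum_{n\ge1}\frac{n^{n-1}}{n!}w^n,
\end{equation}
where $\mc T$ is the tree function, $\mc Te^{-\mc T}=w$. This is Moore's approximation. The function $\mc T$ has a square root branch point at $w=1/e$, and this point reaches the physical line when $\frac t2|\lambda|e^{t/2}=1/e$. At that time $f$ has size $1/T$, which is our small parameter.

\subsection{Choice of Unknowns and Domain}

The true branch point is displaced from that of \eqref{eq:burgers}, so the difference of the two solutions is more singular than either one. We therefore estimate the inverse function, which remains regular. Set
\[
J=\frac f{\partial f},\qquad \kappa=-\frac{\partial J}{\partial f}.
\]
For \eqref{eq:burgers} one has $J=1-tf/2$ and $\kappa=t/2$. The branch point is a zero of $J$, and the bound $\kappa=t/2+O(1)$ forces it to be of square root type. Following the inverse of a gradient along characteristics is classical in the study of shocks \cite{Lax}.

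We work in a domain with a re-entrant corner, like those of singularity analysis \cite{FO}. Its vertex is determined by the solution: at late times it is the point where $J=\sigma$, and in the end we let $\sigma\to0$. Both families of characteristics leave this domain, so the maximum principle gives estimates with no loss of derivatives. Complex domains adapted to characteristics were used for the Muskat problem in \cite{CCFG}.

The main difficulty arises when the branch point is at a small distance $d$ from the physical line. Its mirror image is then close by, and the terms that Moore neglects become unbounded. We show that they contribute $O(d^{-5/8})$ to $D_+\kappa$. Since $d$ decreases at speed close to $\frac12$, this is integrable in time. The mirror image also bends the characteristics, and we compensate by slowly decreasing the angle of the domain.

\subsection{Organization of the Paper}

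Section~\ref{sec:bootstrap} states the two steps and deduces Theorem~\ref{thm:main}. Section~\ref{sec:equation} derives the equations. Section~\ref{sec:approx} compares $f$ with the tree function. Section~\ref{sec:nonlocal} bounds $S_\pm$, and Section~\ref{sec:transport} completes the a priori estimates. Section~\ref{sec:continuation} contains the continuation argument.

\subsection{Notation}

We put $L=\log(1/\epsilon)$ and $\eta=1/L$. Points of $\C/2\pi i\Z$ are represented with imaginary part in $[-\pi,\pi]$, and differences of angles are taken modulo $2\pi$. Implicit constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $M$ and on the bootstrap constant $A$ below. The letter $C_0$ denotes constants that depend only on $M$. None of them depends on $\epsilon$ or $\sigma$, and $\epsilon$ is always small in terms of $M$ and $A$.

For $\beta>0$ let
\[
\Delta_\beta=\{X\in\C/2\pi i\Z:\ \Re X\le\beta|\Im X|\}.
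\]
Its image under $w=e^X$, with $w=0$ added, is compact and star-shaped. A function is \emph{holomorphic on} $\Delta_\beta$, or on a translate of it, if it is holomorphic in a neighborhood of this compact set in the variable $w$. The maximum principle applies to such functions.

\section{Bootstrap Argument}\label{sec:bootstrap}

We use the local existence theorem of \cite{SSBF}, which rests on the abstract Cauchy--Kovalevskaya theorem \cite{Nishida}, in the following form.

\begin{proposition}\label{prop:local}
There is $c_0>0$ with the following property. If $z_0-x$ is periodic and holomorphic in $|\Im x|<\sigma$, and $|z_0'-1|\le c_0$ there, then \eqref{eq:BR} has a unique analytic solution with datum $z_0$ on a time interval whose length depends only on $\sigma$. This solution is holomorphic in $|\Im x|<\sigma/2$.
\end{proposition}

Fix $0<\sigma\le\eta^2$ and define
\[
\mu(t)=\max\Big\{0,\ \frac L8-\frac t4+\sqrt L\,(1-e^{-t/2})\Big\},\qquad \theta=\frac t2+\mu,\qquad \nu=\sigma+(1-\sigma)\frac\mu\theta .
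\]
The only role of $\mu$ is to keep the vertex away from the branch point at early times. We have $\mu=0$ and $\nu=\sigma$ for $t\ge L$. For $0\le t\le3L$,
\begin{equation}\label{eq:theta}
\frac L8\le\theta\le2L,\qquad |\dot\nu|\le1,\qquad \dot\theta=\begin{cases}\frac14+\frac12\sqrt L\,e^{-t/2}&\text{if }\mu>0,\\ \frac12&\text{if }\mu=0.\end{cases}
\end{equation}
At the one time where $\dot\mu$ jumps, all statements hold for one-sided derivatives.

Given a curve $\zeta(t)\in\C/2\pi i\Z$, the vertex, we write
\[
d=\Re\zeta,\qquad X=\xi-\zeta,\qquad r=\min\{1,|X|\},\qquad q=\nu+r^{1/2},\qquad \rho=\min\{1,d+|X|\}.
\]
Let $\beta_0\le\frac1{20}$ be the absolute constant of Lemma~\ref{lem:tree}, and set
\[
\omega(t)=e^{-t/2}+e^{-d}\min\{1,d\}^{-5/8},\qquad \beta(t)=\beta_0-\eta^{1/2}\int_0^t\omega .
\]
The domain and two of its subsets are
\[
\Omega(t)=\zeta(t)+\Delta_{\beta(t)},\qquad \Omega_+=\Omega\cap\{\Re\xi\ge0\},\qquad \mc Z=\Omega\cap\{\Re\xi\ge\beta_0\rho/16\}.
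\]

\begin{definition}
Let $A\ge1$. A time $t_0\in[0,3L]$ is \emph{admissible} if the analytic solution exists on $[0,t_0]$ and there is a continuous curve $\zeta$, starting at the point given by Lemma~\ref{lem:data}, such that the following hold on $[0,t_0]$.
\begin{enumerate}[label=(A\arabic*)]
\item We have $d\ge\sigma$ and $\beta\ge\beta_0/2$, and $d\ge L/4$ when $t\le L$.
\item The functions $f$ and $g$ are holomorphic on $\Omega(t)$ and jointly continuous in a neighborhood of the space-time domain. Moreover, $J(\zeta)-\mu f(\zeta)=\sigma$.
\item On $\Omega(t)$ we have $|\kappa-t/2|\le\eta^{-1/2}$ and, for $k=1,2$,
\begin{equation}\label{eq:boot}
A^{-1}\le\frac{|f|}{\eta|e^X|}\le A,\qquad A^{-1}\le\frac{|J|}{q}\le A,\qquad |\partial^kg|\le A\eta|e^X|q^{1-2k}.
\end{equation}
\end{enumerate}
\end{definition}

By \eqref{eq:boot}, $J$ and $\kappa$ are holomorphic on $\Omega$, and $J=1$ at $e^\xi=0$. By (A1),
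\begin{equation}\label{eq:weights}
\nu\le\rho\quad\text{and}\quad q^2\le4\rho\quad\text{on }\Omega,\qquad \Re\xi\ge\beta_0\rho/4\quad\text{on }\partial\Omega .
\end{equation}
In particular $\partial\Omega\subset\mc Z$.

\begin{theorem}[A priori estimates]\label{thm:apriori}
There is $A=A(M)$ such that, for small $\epsilon$ and every $\sigma\in(0,\eta^2]$, the time $0$ is admissible, and the following hold on $[0,t_0]$ whenever $t_0$ is admissible.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The bounds \eqref{eq:boot} hold with $A/2$ in place of $A$. On $\Omega$ we have $|\kappa-t/2|\lesssim1$, $|\partial g|\lesssim\eta q^{-1/2}$ and $\Re J>0$.
\item On $\Omega_+$ we have $|u|+|v|\lesssim\eta$ and $|\partial u|+|\partial v|\lesssim\eta/q$. On the physical line, $|u_t|+|v_t|\lesssim\min\{1,d\}^{-1/2}$.
\item We have $\dot\zeta=-\frac12+O(\eta^{1/2})$, and $\dot\zeta=-a(\zeta)+O(\sigma)$ when $t\ge L$. Moreover $t_0\le5L/2$, $\beta\ge3\beta_0/4$, and $d\ge L/3$ when $t\le L$.
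\item For $\xi\in\partial\Omega$ and $V=\pm a(\xi)-\dot\zeta$,
\begin{equation}\label{eq:outflow}
\Re V-\beta|\Im V|-\dot\beta\,|\Im X|\gtrsim\eta q .
\end{equation}
\item On $\mc Z\cap\{\Re X\ge-1\}$ we have $|D_+J+af|\lesssim\eta\omega|J|$ and $|D_+\kappa-\frac12|\lesssim\eta+\omega$.
\item We have $\theta f(\zeta)=1+O(\eta)$ and $\lambda\, e^{t/2+\zeta}=\theta^{-1}e^{\nu-1}(1+O(\eta))$.
\end{enumerate}
\end{theorem}

Along a curve with velocity $V+\dot\zeta$, the left side of \eqref{eq:outflow} is a lower bound for the derivative of $\Re X-\beta|\Im X|$. Thus (d) says that both families of characteristics, followed backward in time, stay in $\Omega$.

\begin{theorem}[Continuation]\label{thm:continuation}
For every $\sigma\in(0,\eta^2]$ there is an admissible time $T_\sigma$ with $d(T_\sigma)=\sigma$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: the limit $\sigma\to0$.} By (c), we can choose $\sigma_n\to0$ such that $T_{\sigma_n}\to T\in(L,5L/2]$ and the vertices converge, locally uniformly on $[0,T)$, to a Lipschitz curve $\zeta_*$. It satisfies $\Re\zeta_*(t)\approx T-t$, so $\zeta_*(T)=ix_*$ for some real $x_*$. The solution does not depend on $\sigma$, and it exists on $[0,T)$.

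The bounds (a), (b) and \eqref{eq:boot} pass to the interior of $\Omega_*(t)=\zeta_*(t)+\Delta_{\beta_0/2}$, with $X=\xi-\zeta_*$, and with $q=r^{1/2}$ for $t\ge L$. Letting $n\to\infty$ in (f) at $t=T_{\sigma_n}$ gives
\[
\lambda\, e^{T/2+ix_*}=\frac2{eT}\big(1+O(\eta)\big).
\]
Since $\eta\approx1/T$, this is (i).

By (b), the functions $u,v$ are $O(\eta)$ in $C^{1/2}$, and their time derivatives are $O((T-t)^{-1/2})$ near $T$. Hence they converge uniformly as $t\to T$, and so does $z$ by \eqref{eq:BR}. By Vitali's theorem, $f$ and $g$ converge in the interior of $\Omega_*(T)$, which contains every point of the physical line except $ix_*$. This proves (ii).

The functions $f$ and $a$ are uniformly $\frac12$-H\"older in $\xi$ on $\Omega_+$. They therefore have limits $f_*$ and $a_*$ as $(\xi,t)\to(ix_*,T)$ in that set. By (b), (c) and (f),
\begin{equation}\label{eq:limits}
\begin{gathered}
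f_*=\frac2T(1+O(\eta)),\qquad a_*=\frac1{2|z_x(x_*,T)|^2}=\frac12+O(\eta),\\
\zeta_*(t)=ix_*+(a_*+o(1))(T-t).
\end{gathered}
\end{equation}

\emph{Step 2: $\kappa$ has a limit at $(ix_*,T)$.} In this step $\epsilon$ is fixed, constants may depend on it, and $o(1)$ refers to a parameter $\tau\to0$. Put $t_1=T-\tau$ and take $t\in[T-\tau^2,T)$. Work with $\sigma=\sigma_n$, where $n$ is large in terms of $\tau$ and $t$. Let $\xi\in\partial\Omega(t)$ satisfy $|X|\le\tau^4$, so that $|J(\xi,t)|\lesssim\tau^2$.

Follow the characteristic $\dot\xi=-a$ backward from $(\xi,t)$ to a point $(\xi_1,t_1)$. It stays in $\Omega$ by (d). Going backward, $\Re\xi$ grows at rate at least $\frac13$ and $\rho$ at rate at most $1$. By \eqref{eq:weights}, the characteristic therefore stays in $\mc Z$. Since $\int_{t_1}^t\omega\lesssim\tau^{3/8}$, part (e) gives
\begin{equation}\label{eq:foot}
J(\xi_1,t_1)=a_*f_*\tau\,(1+o(1)),\qquad \kappa(\xi,t)=\kappa(\xi_1,t_1)+o(1).
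\end{equation}

By the definitions of $J$ and $\kappa$,
\begin{equation}\label{eq:J2}
\partial(J^2)=-2\kappa f .
\end{equation}
The right side is within $\frac1{10}$ of $-2$ when $t_1$ is near $T$ and $|X|\lesssim\tau$. Also $J(\zeta)=\sigma$ and $\arg(a_*f_*)=O(\eta)$. So \eqref{eq:foot} places $\xi_1$ in the sector $|\arg(\zeta_*(t_1)-\xi_1)|\le\pi/4$, at distance $\approx\tau^2$ from its tip. Near the tip of this convex sector $J^2$ is bi-Lipschitz, by \eqref{eq:J2}. Hence the points $\xi_1$, for all choices of $t$, $n$ and $\xi$, lie in a set of diameter $o(\tau^2)$. The function $\kappa(\cdot,t_1)$ is bounded and holomorphic in $\Omega_*(t_1)$, so by Cauchy's estimate it varies by $o(1)$ on this set.

We have found a number $\kappa_\tau$, depending only on $\tau$, such that $\kappa=\kappa_\tau+o(1)$ on $\partial\Omega(t)\cap\{|X|\le\tau^4\}$. Seen from a point with $|X|\le\tau^5$, the rest of $\partial\Omega(t)$ has harmonic measure $O(\tau^{1/2})$. Since $\kappa$ is bounded, $\kappa=\kappa_\tau+o(1)$ on $\Omega(t)\cap\{|X|\le\tau^5\}$. Letting $n\to\infty$, we see that $\kappa$ satisfies the Cauchy criterion as $(\xi,t)\to(ix_*,T)$ inside $\Omega_*$. Its limit is $\kappa_*=T/2+O(1)$, with the constant from (a).

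\emph{Step 3: the profile.} Integrating \eqref{eq:J2} from $\zeta_*$, where $J=0$, gives $J^2=-2\kappa_*f_*X(1+o(1))$ as $(\xi,t)\to(ix_*,T)$. Since $\Re J>0$,
\[
\partial f=\frac fJ=\frac{b_*+o(1)}{\sqrt{\zeta_*(t)-\xi}},\qquad b_*=\sqrt{\frac{f_*}{2\kappa_*}}=\frac{\sqrt2}T(1+O(\eta)).
\]
On the physical line, $u_x=-2\Im\partial f$ and $|v_x|\le2|\partial g|\lesssim|X|^{-1/4}$. Finally $z_{xx}/z_x=P_x$, so \eqref{eq:profile} follows from \eqref{eq:limits}. The case $t=T$ follows by continuity.
\end{proof}

\section{Analysis of the Equation}\label{sec:equation}

For $\Re\xi>0$, the projection onto nonpositive frequencies is
\[
\Pi^cF(\xi)=\frac1{2\pi}\int_0^{2\pi}\frac{F(ix')}{1-e^{ix'-\xi}}\,dx'.
\]
Define
\[
\mc R=\frac1{2\pi}\int_0^{2\pi}K(x,x')P_x(x')\,dx',\qquad K(x,x')=\frac{z_x(x)^2}{z_x(x')}\cot\frac{z(x)-z(x')}2-\cot\frac{x-x'}2 .
\]
The singularity of $K$ at $x=x'$ is removable. On the physical line put $R_\pm=\Im\mc R\mp\Re\mc R$. These functions extend holomorphically as linear combinations of $\mc R$ and $\mc R^*$.

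\begin{proposition}
An analytic solution satisfies
\begin{equation}\label{eq:uv}
u_t=a(|D|u+R_+),\qquad v_t=a(-|D|v+R_-).
\end{equation}
It also satisfies \eqref{eq:fg}, where for $\Re\xi>0$, with $u_+=u$ and $u_-=v$,
\begin{equation}\label{eq:S}
S_\pm=\pm\frac1{2\pi}\int_0^{2\pi}\frac{a(\xi)-a(ix')}{1-e^{ix'-\xi}}\,(|D|u_\pm)(ix')\,dx'+aR_\pm-\Pi^c(aR_\pm).
\end{equation}
\end{proposition}

\begin{proof}
Write $x'=x+y$ in \eqref{eq:BR}, differentiate in $x$, and integrate by parts in $y$. This gives
\[
\ov z_{xt}=\frac{z_x}{4\pi i}\pv\int_0^{2\pi}\cot\frac{z(x)-z(x')}2\;\partial_{x'}\frac1{z_x(x')}\,dx'.
\]
Divide by $\ov z_x$ and use $|D|P=\frac1{2\pi}\pv\int\cot\frac{x-x'}2P_x(x')\,dx'$. We obtain $\ov P_t=ia(|D|P+\mc R)$. Since $u=\Im P-\Re P$ and $v=-\Im P-\Re P$, this is \eqref{eq:uv}.

Now apply $\Pi=I-\Pi^c$ to \eqref{eq:uv}. We have $\Pi|D|u=\partial f$, so
\[
\Pi(a|D|u)=a\,\partial f+a\,\Pi^c|D|u-\Pi^c(a|D|u),
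\]
and likewise for $v$. This gives \eqref{eq:S}.
\end{proof}

On an admissible interval we continue $z$ and $z^*$ to $\Omega_+$ by integrating $e^P$ and $e^{P^*}$. The identities above, in time-integrated form, extend to $\Omega_+$ by analytic continuation. In particular $f$ and $g$ are $C^1$ in time there. Put
\[
h=u+v-f,\qquad E=a\,\partial h+J\,\partial(S_+/f),
\]
so that $a=\frac12e^{f+h}$.

\begin{lemma}
On an admissible interval,
\begin{align}
D_+J&=-af-JE,\label{eq:DJ}\\
D_+\kappa&=a(1+f)+aJ\,\partial h-\kappa E+\frac{J^2}f\,\partial E-\frac{\kappa J}f\,\partial S_+ .\label{eq:Dkappa}
\end{align}
The vertex moves according to
\begin{equation}\label{eq:vertex}
\dot\zeta=-a(\zeta)-\Xi,\qquad \Xi=\frac J{\kappa+\mu}\Big(a+\dot\mu+\frac{JE}f+\frac{\mu S_+}f\Big)\Big|_{\xi=\zeta}.
\end{equation}
\end{lemma}

\begin{proof}
For any $F$ we have $D_+\partial F=\partial D_+F+\partial a\,\partial F$. Taking $F=\log f$, for which $\partial F=1/J$, gives
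\[
D_+J=-J\,\partial a-J^2\partial(S_+/f).
\]
Since $J\,\partial a=af+aJ\,\partial h$, this is \eqref{eq:DJ}. The same rule gives
\[
D_+\kappa=-\frac{\partial(D_+J)}{\partial f}-\kappa\,\frac{\partial S_+}{\partial f},
\]
and \eqref{eq:Dkappa} follows from $1/\partial f=J/f$.

Finally, let $\Psi=J-\mu f$. Then $\partial\Psi=-(\kappa+\mu)f/J$, which does not vanish at $\zeta$ by (A3), and $D_+\Psi=-(a+\dot\mu)f-JE-\mu S_+$. Differentiating $\Psi(\zeta(t),t)=\sigma$ gives \eqref{eq:vertex}.
\end{proof}

\begin{lemma}\label{lem:data}
At $t=0$ we have $\hat u(1)=\lambda(1+O(\epsilon))$. There is a point $\zeta(0)$ with $J-\mu f=\sigma$ and $d(0)=L-\log L+O(1)$. Within distance $1$ of $\Omega(0)$,
\[
C_0^{-1}\le\frac{|f|}{\eta|e^X|}\le C_0,\qquad |J-1|\le C_0\eta,\qquad |\kappa|\le C_0,\qquad |\partial g|+|\partial^2g|\le C_0\eta|e^X|.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:data}, $|\hat s_0(n)|\le M\epsilon^{|n|}$. So $|s_0'|\le\frac12$ on a strip $|\Im x|\le L-C_0$, and $u,v$ are bounded there. Hence $f$ and $g$ are bounded holomorphic functions of $W=\epsilon e^\xi$ on a disc $|W|\le1/C_0$, and they vanish at $W=0$.

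On the physical line $u=-\Re((1+i)s_0')+O(\epsilon^2)$, so $\hat u(1)=\lambda+O(\epsilon^2)$ by \eqref{eq:lambda}. Thus $f=\lambda_1W+O(W^2)$ with $1/(2M)\le|\lambda_1|\le2M$. It follows that $J=1+O(W)$ and $\kappa=O(1)$ near $W=0$. Since $\mu(0)=1/(8\eta)$, Rouch\'e's theorem gives a root $W=8\eta\lambda_1^{-1}(1+O(\eta))$ of $J-\mu f=\sigma$. This root defines $\zeta(0)$, and the bounds follow.
\end{proof}

\section{Comparison with the Approximate Solution}\label{sec:approx}

For $\nu\in(0,1]$ and $y=1-\nu$, let
\[
\Phi_\nu(w)=y^{-1}\mc T(ye^{-y}w),
\]
with $\Phi_1(w)=w$. This is the solution of $\Phi e^{y(1-\Phi)}=w$ that vanishes at $w=0$. Its Taylor coefficients are nonnegative, and $\Phi_\nu(1)=1$.

\begin{lemma}\label{lem:tree}
There are absolute constants $\beta_0\in(0,\frac1{20}]$ and $c>0$ such that $\Phi=\Phi_\nu(e^X)$ is holomorphic on $\Delta_{2\beta_0}$ and satisfies there, with absolute implicit constants,
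\begin{gather}
|\Phi|\approx|e^X|,\qquad |1-y\Phi|\approx q,\qquad |1-\Phi|\lesssim r^{1/2},\label{eq:tree1}\\
\Re(1-y\Phi)\ge cq,\qquad \tfrac12\Re(1-\Phi)+\tfrac18\nu-\beta_0|1-\Phi|\ge cq .\label{eq:tree2}
\end{gather}
\end{lemma}

\begin{proof}
The function $\mc T(w/e)$ is holomorphic in $\C\setminus[1,\infty)$ and does not take the value $1$ there. As $w\to1$ we have $1-\mc T(w/e)\sim\sqrt{2(1-w)}$; see \cite{Lambert}.

Let $Q$ be the compact star-shaped image of $\Delta_{1/10}$ under $w=e^X$. On $Q$, the number $1-w$ stays in a closed sector that avoids the negative axis, and $|1-w|\approx r$. By compactness, $|1-\mc T(w/e)|\approx|1-w|^{1/2}$ on $Q$. Put $k=ye^{1-y}\in[0,1)$, so that $y\Phi=\mc T(kw/e)$ and $1-k\approx\nu^2$. Then
\[
|1-y\Phi|^2\approx|(1-k)+k(1-w)|\approx\nu^2+r\approx q^2 .
\]
Also $\Phi/w=e^{y(\Phi-1)}$ has modulus $\approx1$. Since $\partial_X\Phi=\Phi/(1-y\Phi)$, we get $|\partial_X\Phi|\lesssim|e^X|/q$. Integrating from $X=0$ completes \eqref{eq:tree1}.

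On the disc $|w|\le1$ we have $\Re(1-\mc T(w/e))\gtrsim|1-w|^{1/2}$. This follows from the square root behavior near $w=1$, and from $|\mc T|\le1$ and $\mc T\ne1$ elsewhere. Also $|\Phi|\le1$ on this disc. So for $\Re X\le0$,
\[
\Re(1-\Phi)\ge0,\qquad \nu+\Re(1-\Phi)\ge\Re(1-y\Phi)\gtrsim q .
\]
A point of $\Delta_{2\beta_0}$ with $\Re X>0$ is at horizontal distance $O(\beta_0r)$ from the line $\Re X=0$. Over this distance $\Phi$ changes by $O(\beta_0q)$. This gives \eqref{eq:tree2} when $\beta_0$ is small.
\end{proof}

From now until the end of Section~\ref{sec:transport}, $t_0$ is admissible and $t\le t_0$. We have $|\kappa|\lesssim\eta^{-1}$ and
\[
\partial f=\frac fJ,\qquad \partial J=-\kappa\,\partial f,\qquad \partial^2f=\frac{\partial f\,(1-\partial J)}J .
\]
Hence \eqref{eq:boot} gives, on $\Omega$ and for $k=1,2$,
\begin{equation}\label{eq:basic}
|f|+|g|\lesssim\eta|e^X|,\qquad |\partial^kf|+|\partial^kg|\lesssim\eta|e^X|q^{1-2k},\qquad |\partial J|\lesssim q^{-1}.
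\end{equation}

\begin{lemma}\label{lem:comparison}
Let $\delta=\eta\,(1+\max_\Omega|\kappa-t/2|)\le2\eta^{1/2}$. Then
\[
\theta f(\zeta)=1+O(\delta),\qquad J(\zeta)=\nu(1+O(\delta)).
\]
Moreover, there is a map $\xi\mapsto\tilde X$ from $\Omega$ to $\Delta_{2\beta_0}$, with $|\tilde X-X|\lesssim\delta r$, such that
\[
f=f(\zeta)\,\Phi_\nu(e^{\tilde X}),\qquad J=1-y\,\Phi_\nu(e^{\tilde X})+O(\delta q).
\]
\end{lemma}

\begin{proof}
Integrate $\partial J=-\kappa\,\partial f$ along a horizontal half-line from $\Re\xi=-\infty$. By \eqref{eq:basic},
\begin{equation}\label{eq:Jfar}
J=1-\frac t2f+O(\delta|e^X|).
\end{equation}
At $\zeta$, together with (A2), this gives $\theta f(\zeta)=1-\sigma+O(\delta)$. Therefore $J(\zeta)=\sigma+\mu f(\zeta)=\nu(1+O(\delta))$. Since $y=(1-\sigma)t/(2\theta)$, we also get $\kappa f(\zeta)=y+O(\delta)$ throughout $\Omega$.

Let $\phi=f/f(\zeta)$. Integrating $\partial J=-\kappa f(\zeta)\,\partial\phi$ along the segment from $\zeta$ to $\xi$ gives
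\[
J=J(\zeta)+y(1-\phi)+O(\delta r^{1/2})=1-y\phi+O(\delta q).
\]
Combining this with \eqref{eq:Jfar} in the region $\Re X\le-1$, we find that $(1-y\phi)/J=1+O(\delta|e^X|)$.

Define $\tilde X=\int_\zeta^\xi(1-y\phi)/J$. Then $\tilde X-X$ is holomorphic on $\Omega$ and is $O(\delta r)$, so $\tilde X\in\Delta_{2\beta_0}$. Since $\partial\log\phi=1/J$ and $\phi(\zeta)=1$, we have $\phi\,e^{y(1-\phi)}=e^{\tilde X}$. Hence $\phi$ and $\Phi_\nu(e^{\tilde X})$ agree near $e^\xi=0$, and therefore on all of $\Omega$.
\end{proof}

\section{Nonlocal Estimates}\label{sec:nonlocal}

\begin{lemma}\label{lem:uv}
On $\Omega_+$, for $k=1,2$,
\begin{gather}
|\partial^kf^*|+|\partial^kg^*|\lesssim\eta e^{-d}\rho^{1/2-k},\label{eq:mirror}\\
|u|+|v|\lesssim\eta|e^X|,\qquad |\partial^ku|+|\partial^kv|\lesssim\eta|e^X|q^{1-2k}.\label{eq:uvbounds}
\end{gather}
On the physical line,
\begin{equation}\label{eq:line}
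|P_x|+\big||D|u\big|+\big||D|v\big|\lesssim\eta e^{-d}\rho^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
If $\xi\in\Omega_+$, the reflected point has relative position $X^*=-\ov\xi-\zeta$. It satisfies $\Re X^*\le-d$ and $|X^*|\ge\max\{d,|X|\}$. So \eqref{eq:basic} gives \eqref{eq:mirror}, and also $|f^*|+|g^*|\lesssim\eta e^{-d}$.

The periodicity of $z-x$ means that $e^P$ has mean $1$. Hence $e^{-\hat P(0)}$ is the mean of $e^{P-\hat P(0)}$, which is $1+O(\eta^2e^{-2d})$. Thus $\hat u(0)$ and $\hat v(0)$ are $O(\eta^2e^{-2d})$. Now \eqref{eq:uvbounds} follows from $e^{-d}\le|e^X|$ and $q^2\le4\rho$. The bound \eqref{eq:line} follows from \eqref{eq:mirror}, because $|D|u=\partial f-\partial f^*$ and $|\partial f|=|\partial f^*|$ on the physical line, and likewise for $v$.
\end{proof}

\begin{proposition}\label{prop:sources}
On the physical line, $|R_\pm|\lesssim\eta^2e^{-2d}\rho^{-1/8}$. On $\mc Z$, for $k=1,2$,
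\begin{equation}\label{eq:sources}
|S_\pm|\lesssim\eta^2e^{-d}\rho^{-1/8},\qquad |\partial^kS_\pm|\lesssim\eta^2e^{-d}\rho^{-5/8}q^{1-2k}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi=ix\in\Omega_+$, let $x'$ be real, and put $\ell=\min\{1,|x-x'|\}$. Let $\mc K$ be the kernel $K$, the corresponding kernel of $\mc R^*$, or the kernel $(a(\xi)-a(ix'))/(1-e^{ix'-\xi})$ of \eqref{eq:S}. We claim that
\begin{equation}\label{eq:kernel}
|\mc K|\lesssim\eta|e^X|\ell^{-1/2}\quad\text{on }\Omega_+,\qquad |\partial^k\mc K|\lesssim\eta\,\ell^{-1}q^{1-2k}\quad\text{on }\mc Z .
\end{equation}

\emph{Proof of the claim.} Join $\xi$ to $ix'$ by a horizontal segment followed by a segment of the physical line. This path lies in $\Omega_+$ and has length at most $\sqrt2|x-x'|$. By \eqref{eq:uvbounds}, the oscillation of $u$ and $v$ along it is $O(\eta|e^X|\ell^{1/2})$. On $\mc Z$ we also have $\ell\gtrsim\rho\gtrsim q^2$. For the third kernel, \eqref{eq:kernel} now follows from \eqref{eq:uvbounds} and the product rule.

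For $K$, write $p=z_x(x)$ and $p'=z_x(x')$. Suppose first that $|x-x'|\le1$, and let $\mathsf s=(z(x)-z(x'))/(x-x')$. Then
\[
K=\frac{2N}{x-x'}+K_0,\qquad N=\frac{p^2}{p'\,\mathsf s}-1,
\]
where $K_0$ is a holomorphic function of $(x-x',p,p',\mathsf s)$ that vanishes when $p=p'=\mathsf s=1$. We have
\[
|p-p'|+|p-\mathsf s|\lesssim\eta|e^X|\ell^{1/2},\qquad \mathsf s_x=\frac{p-\mathsf s}{x-x'},\qquad \mathsf s_{xx}=\frac{p_x-2\mathsf s_x}{x-x'} .
\]
So $|N|\lesssim\eta|e^X|\ell^{1/2}$ and $|K_0|\lesssim\eta|e^X|$. On $\mc Z$ we also get $|\partial^kN|+|\partial^kK_0|\lesssim\eta q^{1-2k}$. This gives \eqref{eq:kernel}.

Suppose next that $|x-x'|\ge1$. Integrating $z_x-1$ along the path shows that $m=z(x)-z(x')-(x-x')$ is $O(\eta|e^X|)$. The cotangents stay away from their poles. So $K$ is a function of $(x-x',p,p',m)$ with bounded derivatives, and it vanishes when $p=p'=1$ and $m=0$. This again gives \eqref{eq:kernel}. The kernel of $\mc R^*$ is the same as $K$ with $z^*$ in place of $z$.

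\emph{Integration.} Write $\rho'=\rho(ix')$, and note that $\rho'\gtrsim|x'-\Im\zeta|$. By the triangle inequality $\rho\lesssim\ell+\rho'$. Therefore, on $\Omega_+$,
\[
\int\ell^{-1/2}\rho'^{-1/2}\,dx'\lesssim\rho^{-1/8}\int\big(\ell^{-3/8}\rho'^{-1/2}+\ell^{-1/2}\rho'^{-3/8}\big)\,dx'\lesssim\rho^{-1/8}.
\]
On $\mc Z$ we have $\ell\gtrsim\rho+|x'-\Im\xi|$. So for $0<\gamma<1$ and $j\ge0$,
\begin{equation}\label{eq:integral}
\int\ell^{-1-j}\rho'^{-\gamma}\,dx'\lesssim\rho^{-j-\gamma}.
\end{equation}

Together with \eqref{eq:line} and \eqref{eq:kernel}, these inequalities give the bound for $R_\pm$ on the physical line, where $|e^X|=e^{-d}$. They also give \eqref{eq:sources} for the first two terms of \eqref{eq:S}. For the third term, \eqref{eq:integral} gives
\[
|\partial^j\Pi^c(aR_\pm)|\lesssim\eta^2e^{-d}\rho^{-j-1/8},\qquad j=0,1,2 .
\]
This suffices because $q^2\le4\rho$.
\end{proof}

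On $\mc Z\cap\{\Re X\ge-1\}$ we have $|f|\approx\eta$. There, \eqref{eq:basic} and \eqref{eq:sources} give
\begin{equation}\label{eq:Sf}
|S_+/f|\lesssim\eta e^{-d}\rho^{-5/8},\qquad |\partial^k(S_+/f)|\lesssim\eta e^{-d}\rho^{-5/8}q^{1-2k}.
\end{equation}

\section{Transport Estimates}\label{sec:transport}

\subsection{Motion of the Vertex}

\begin{lemma}\label{lem:speed}
Part \textup{(c)} of Theorem~\ref{thm:apriori} holds, and $\int_0^{t_0}\omega\le C_0$.
\end{lemma}

\begin{proof}
At $\zeta$ we have $q=\nu\le\rho$. By \eqref{eq:uvbounds} and \eqref{eq:Sf},
\[
|JE/f|\lesssim1+\nu\rho^{-5/8}\lesssim1 .
\]
Also $|\mu S_+/f|\lesssim1$, because $\rho=1$ whenever $\mu\ne0$. Since $|\kappa+\mu|\gtrsim\eta^{-1}$, we obtain $|\Xi|\lesssim\nu\eta(1+|\dot\mu|)$. As $a=\frac12+O(\eta)$, this gives both formulas for $\dot\zeta$.

Consequently $d(t)=L-\log L-t/2+O(1+\eta^{1/2}t)$, which gives the bounds on $t_0$ and $d$. Since $\dot d\le-\frac13$, we have $\int\omega\le C_0$, and the bound on $\beta$ follows.
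\end{proof}

\subsection{Control of the Decaying Mode}

Let $m(t)=e^{-t/2}+e^{-d}\min\{1,d\}^{-1/4}$, so that $m\le\omega$.

\begin{proposition}\label{prop:g}
On $\Omega$,
\[
|\partial g|+q^2|\partial^2g|\le C_0\,\eta\,|e^X|\min\{m(t),\,q^{-1/2}\}.
\]
\end{proposition}

\begin{proof}
The function $G=\partial g$ satisfies
\begin{equation}\label{eq:G}
D_-G=-\partial a\,G+\partial S_-,\qquad D_-\partial G=-2\,\partial a\,\partial G-\partial^2a\,G+\partial^2S_- .
\end{equation}

\emph{Step 1: backward characteristics.} Take $\xi_0\in\partial\Omega(t)$, and let $X_0,q_0,\rho_0$ be the values of $X,q,\rho$ at $(\xi_0,t)$. Put $c_1=\beta_0/8$ and $\tau=\min\{t,c_1\rho_0\}$. Follow the characteristic $\dot\xi=a$ backward for a time $\tau$. By Lemma~\ref{lem:speed}, at time $t-s$ it satisfies
\[
X=X_0-s\,(1+O(\eta^{1/2})),\qquad d(t-s)\ge d(t)+s/3 .
\]
So it lies in $\Omega(t-s)$, at distance at least $s/2$ from the boundary. Moreover $q^2\gtrsim q_0^2+s$, $\rho_0/2\le\rho\le2\rho_0$, and $\Re\xi\ge\beta_0\rho_0/8$ by \eqref{eq:weights}. In particular the characteristic stays in $\mc Z$. By \eqref{eq:uvbounds} and \eqref{eq:sources}, the integrals along it satisfy
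\begin{equation}\label{eq:along}
\begin{aligned}
\int|\partial a|\,ds&\lesssim\eta, &\qquad \int|\partial S_-|\,ds&\lesssim\eta^2e^{-d}\rho_0^{-1/8},\\
\int|\partial^2a|\,ds&\lesssim\eta q_0^{-1}, &\qquad \int|\partial^2S_-|\,ds&\lesssim\eta^2e^{-d}\rho_0^{-5/8}q_0^{-1},
\end{aligned}
\end{equation}
where $d=d(t)$.

\emph{Step 2: a bound that is uniform in space.} Let $H(t)=\max_{\Omega(t)}|e^{-X}G|$. By \eqref{eq:G} and \eqref{eq:along},
\begin{equation}\label{eq:recursion}
|e^{-X_0}G(\xi_0,t)|\le(1+C\eta)\,e^{-3\tau/4}H(t-\tau)+C\eta^2e^{-d}\rho_0^{-1/8}.
\end{equation}
Suppose that $\tau=c_1\rho_0$. We claim that $e^{-3\tau/4}m(t-\tau)\le(1-c)\,m(t)$ for an absolute constant $c>0$. Indeed, passing from $m(t)$ to the left side increases neither term of $m$. If $d\ge\frac12$, both terms are multiplied by at most $e^{-c_1/8}$. If $d\le\frac12$, the second term is multiplied by at most $(1+c_1/3)^{-1/4}$, and it makes up at least a third of $m(t)$.

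If instead $\tau=t$, then $m(t)\ge\frac12$, and $H(0)\le C_0\eta$ by Lemma~\ref{lem:data}.

By the maximum principle, $H(t)$ is attained on $\partial\Omega(t)$. So $B=\sup_{[0,t_0]}H/m$,  which is finite, satisfies
\[
B\le\max\{C_0\eta,\ (1-c/2)B+C\eta^2\}.
\]
Therefore $H\le C_0\eta m$.

\emph{Step 3: pointwise bounds.} Put $n=e^{-t/2}+e^{-d}\rho_0^{-1/4}$. Then $m(t-\tau)\le C_0n$. By Step 2 and \eqref{eq:along}, $|G|\le C_0\eta n$ along the whole characteristic. At its foot we have $|\partial G|\le C_0\eta n/\rho_0$. This follows from Cauchy's estimate on a disc of radius $\tau/2$ if $\tau=c_1\rho_0$, and from Lemma~\ref{lem:data} if $\tau=t$. The second equation in \eqref{eq:G} now gives
\[
|\partial G(\xi_0,t)|\le C_0\eta n\rho_0^{-1}+C\eta^2nq_0^{-1}+C\eta^2e^{-d}\rho_0^{-5/8}q_0^{-1}\le C_0\eta n\,q_0^{-2}.
\]
Since $n\le C_0\min\{m(t),q_0^{-1/2}\}$, the proposition holds on $\partial\Omega$.

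To pass to the interior, note that $|\nu^2+1-e^X|$ is comparable to $q^2$ on $\Omega$, with absolute constants. We conclude by applying the maximum principle to the subharmonic functions $|e^{-X}\partial^kg|\,|\nu^2+1-e^X|^\gamma$, with $\gamma=k-1$ and $\gamma=k-\frac34$.
\end{proof}

Combining Proposition~\ref{prop:g} with \eqref{eq:mirror}, \eqref{eq:basic} and \eqref{eq:Sf}, we obtain on $\mc Z\cap\{\Re X\ge-1\}$
\begin{equation}\label{eq:hE}
|\partial h|+q^2|\partial^2h|+|E|+q^2|\partial E|+|S_+/f|\lesssim\eta\omega,\qquad |\partial S_+|\lesssim\eta^2\omega q^{-1}.
\end{equation}

\subsection{Control of the Growing Mode}

\begin{proposition}\label{prop:outflow}
Part \textup{(d)} of Theorem~\ref{thm:apriori} holds.
\end{proposition}

\begin{proof}
For the sign $+$ we have $V=1+O(\eta^{1/2})$, and the claim is clear. For the sign $-$, \eqref{eq:vertex} gives $V=a(\zeta)-a(\xi)+\Xi$.

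We first observe that $\nu\omega\lesssim\eta^{1/2}\dot\theta$. If $\mu>0$, then $\omega\le e^{-t/2}+e^{-L/4}$, and this follows from \eqref{eq:theta}. If $\mu=0$, then $\nu=\sigma\le d$, so $\nu\omega\le2\sigma^{3/8}\le2\eta^{3/4}$.

At $\zeta$, \eqref{eq:hE} and $\mu\eta\lesssim\nu$ give $|JE/f|+|\mu S_+/f|\lesssim\nu\omega$. Since $a+\dot\mu=\dot\theta+O(\eta)$, Lemma~\ref{lem:comparison} yields
\[
\theta\,\Xi=\nu\dot\theta\,(1+O(\eta^{1/2})).
\]
Next, integrating $\partial h$ along $\partial\Omega$ gives $|h(\xi)-h(\zeta)|\lesssim\eta\omega|X|$. With $\phi=f/f(\zeta)$, it follows that
\[
\theta\,(a(\zeta)-a(\xi))=\tfrac12(1-\phi)+O(\eta^{1/2}q)+O(\omega|X|).
\]
By Lemma~\ref{lem:comparison}, $\phi=\Phi_\nu(e^{\tilde X})$ with $|\tilde X-X|\le r/2$. Using $\dot\theta\ge\frac14$ and \eqref{eq:tree2}, we obtain
\begin{align*}
\theta\,(\Re V-\beta|\Im V|)&\ge\tfrac12\Re(1-\phi)+\tfrac18\nu-\beta_0|1-\phi|-C\eta^{1/2}q-C\omega|X|\\
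&\ge\tfrac c2\,q-C\omega|X| .
\end{align*}
On $\partial\Omega$ we have $|X|\le2|\Im X|$. Hence $-\theta\dot\beta|\Im X|\ge\frac1{16}\eta^{-1/2}\omega|X|$, and this absorbs the last term.
\end{proof}

\begin{proposition}\label{prop:kappa}
Part \textup{(e)} of Theorem~\ref{thm:apriori} holds, and $|\kappa-t/2|\lesssim1$ on $\Omega$.
\end{proposition}

\begin{proof}
On $\mc Z\cap\{\Re X\ge-1\}$ we have $|f|\approx\eta$, $|J|\approx q$ and $|\kappa|\lesssim\eta^{-1}$. By \eqref{eq:hE}, each of the last four terms of \eqref{eq:Dkappa} is $O(\omega)$, and the first is $\frac12+O(\eta)$. Together with \eqref{eq:DJ}, this proves (e).

Let $Y(t)=\max_{\Omega(t)}|\kappa-t/2|$. This is a continuous function, and the maximum is attained on $\partial\Omega(t)$. Follow the characteristic $\dot\xi=-a$ backward from a maximum point for a short time $s$. It stays in $\Omega$ by Proposition~\ref{prop:outflow}, and in $\mc Z$ by \eqref{eq:weights}. Hence
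\[
Y(t)\le Y(t-s)+C\int_{t-s}^t(\eta+\omega)
\]
for all small $s$, with $C$ independent of $t$. Therefore $Y(t)\le Y(0)+C\int_0^t(\eta+\omega)\lesssim1$, by Lemmas~\ref{lem:data} and~\ref{lem:speed}.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:apriori}}

Lemmas~\ref{lem:tree} and~\ref{lem:comparison} give the first two bounds of \eqref{eq:boot} with absolute constants. Proposition~\ref{prop:g} gives the third with a constant $C_0$. We fix $A$ larger than twice these constants, and large enough that Lemma~\ref{lem:data} makes $t=0$ admissible. The other statements in (a) follow from Propositions~\ref{prop:g} and~\ref{prop:kappa} and from \eqref{eq:tree2}.

Part (b) follows from Lemma~\ref{lem:uv}, Proposition~\ref{prop:sources} and \eqref{eq:uv}. Parts (c), (d) and (e) were proved above.

It remains to prove (f). By Proposition~\ref{prop:kappa}, Lemma~\ref{lem:comparison} holds with $\delta\lesssim\eta$. This gives $\theta f(\zeta)=1+O(\eta)$. Letting $\Re\xi\to-\infty$ in $f=f(\zeta)\Phi_\nu(e^{\tilde X})$, we also get
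\[
\hat u(1,t)\,e^{\zeta}=\theta^{-1}e^{\nu-1}(1+O(\eta)).
\]
In particular $|\hat u(1,t)|\approx\eta e^{-d}$. On the physical line $|a-\frac12|\lesssim\eta e^{-d}$. So \eqref{eq:uv}, \eqref{eq:line} and Proposition~\ref{prop:sources} give
\[
\Big|\frac d{dt}\hat u(1,t)-\frac12\hat u(1,t)\Big|\lesssim\eta^2e^{-2d}\lesssim\eta e^{-d}|\hat u(1,t)| .
\]
Since $\int e^{-d}\,dt\lesssim1$, Lemma~\ref{lem:data} yields $\hat u(1,t)=\lambda e^{t/2}(1+O(\eta))$. This proves (f). \qed

\section{Continuation of the Solution}\label{sec:continuation}

Away from the physical line, the continued solution satisfies a local first-order system. We begin with an existence statement for such systems that records the domain of dependence.

\begin{lemma}\label{lem:diagonal}
Consider the diagonal system
\begin{equation}\label{eq:diagonal}
\partial_tU_k+c_k(U)\,\partial U_k=F_k(\xi,t,U),
\end{equation}
where $c_k$ and $F_k$ are continuous near $(\xi_0,t_0,U_0)$ and holomorphic in $(\xi,U)$. Let $\mc V\subset\C$ be a compact convex set whose interior contains every $c_k(U_0)$, and let $B\ge1$. Then there is $\tau_0>0$ with the following property.

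Suppose that $|t_1-t_0|<\tau_0$, that $\mc O$ is an open convex subset of the disc $|\xi-\xi_0|<\tau_0$, and that the datum $U(\cdot,t_1)$ is holomorphic on $\mc O$ with $|U-U_0|<\tau_0$ and $|\partial U|\le B$. Then \eqref{eq:diagonal} has a solution, holomorphic in $\xi$, on
\[
\{(\xi,t):\ t_1\le t\le t_1+\tau_0,\quad \xi-(t-t_1)\mc V\subset\mc O\}.
\]
At a point $(\xi,t)$, it agrees with any solution with the same datum that is defined near the backward cone $\{(\xi-sV,t-s):V\in\mc V,\ 0\le s\le t-t_1\}$.
\end{lemma}

\begin{proof}
Let $U^0=U_0$, and define $U^{n+1}$ by the linear equations
\[
\partial_tU_k^{n+1}+c_k(U^n)\,\partial U_k^{n+1}=F_k(\xi,t,U^n)
\]
with the given datum. If $U^n=U_0+O(\tau_0)$, the speeds lie in $\mc V$. By convexity, the backward characteristics then stay in the backward cones. So $U^{n+1}$ is defined on the whole set, is holomorphic in $\xi$, and equals $U_0+O(\tau_0)$.

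Along a characteristic, the derivative of $\partial U_k^{n+1}$ is $O((1+|\partial U^n|)(1+|\partial U^{n+1}|))$. Hence $|\partial U^n|\le2B$ for all $n$ if $\tau_0$ is small. The iteration is then a contraction in the supremum norm. The same difference estimate on a backward cone gives uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuation}]
In this proof constants may depend on $\epsilon$ and $\sigma$. The curve $\zeta$ is unique, because $\partial(J-\mu f)\ne0$ along it. Let $t_0\le5L/2$ be the supremum of the admissible times. By Theorem~\ref{thm:apriori}(c), $\zeta$ and $\beta$ extend continuously to $t_0$.

\emph{Step 1: the physical solution.} At admissible times, $z$ is holomorphic in $|\Im x|<\sigma$, with $|z_x-1|\le c_0$ by Theorem~\ref{thm:apriori}(b). By Proposition~\ref{prop:local}, the analytic solution extends past $t_0$ in the strip $|\Im x|<\sigma/2$.

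\emph{Step 2: the local system.} We now regard the solution on the physical line as known. This determines $f^*$ and $g^*$ in $\Re\xi>0$. In that region, $|D|u=\partial u-2\partial f^*$ and $|D|v=\partial v-2\partial g^*$. The terms $R_\pm$ are holomorphic functions of $\xi$ and of the value at $\xi$ of
\[
U=(u,v,z,z^*),
\]
as long as $z(\xi)$ avoids the physical curve and $z^*(\xi)$ avoids its conjugate. This holds on $\Omega\cap\{\Re\xi>0\}$, because the secants there are close to $1$. By the Plemelj formula, \eqref{eq:BR} continues to
\begin{align*}
z_t^*&=\frac1{4\pi i}\int_0^{2\pi}\cot\frac{z(\xi)-z(x')}2\,dx'-\frac{e^{-P}}2,\\
z_t&=-\frac1{4\pi i}\int_0^{2\pi}\cot\frac{z^*(\xi)-\ov z(x')}2\,dx'+\frac{e^{-P^*}}2 .
\end{align*}
Add $a\,\partial z^*=-iae^{P^*}$ and $a\,\partial z=-iae^P$ to these two equations. Together with \eqref{eq:uv}, this shows that $U$ solves a system of the form \eqref{eq:diagonal} with speeds $\pm a$.

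\emph{Step 3: the time $t_0$ is admissible.} We may assume that $t_0>0$. By Vitali's theorem, $f$ and $g$ converge in the interior of $\Omega(t_0)$ as $t\uparrow t_0$. Let $\xi_0\in\partial\Omega(t_0)$. Since $q\ge\sigma$, the function $U$ is Lipschitz on the part of the space-time domain near $(\xi_0,t_0)$. So it has a limit $U_0$ at that point, and $a$ has a limit $a_0$.

The left side of \eqref{eq:outflow} is a concave and Lipschitz function of $V$. Let $\mc V$ be a small closed convex neighborhood of the segment $[-a_0,a_0]$. Then that expression is bounded below by a positive constant for all $V\in\mc V-\dot\zeta(t)$, at all points near $\xi_0$ and all times $t<t_0$ near $t_0$. Thus short backward cones with tip in the domain near $(\xi_0,t_0)$ stay in the domain. Moreover, there is $c>0$ such that, for small $s$, the $cs$-neighborhood $\mc O$ of $\xi_0-s\mc V$ lies in $\Omega(t_0-s)$.

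Apply Lemma~\ref{lem:diagonal} with $t_1=t_0-s$ and $s$ much smaller than $\tau_0$. We obtain a solution in a full neighborhood of $(\xi_0,t_0)$, which agrees with $U$ in the domain for $t<t_0$. The extensions at different boundary points are compatible, since each is the analytic continuation of $U$ along horizontal lines. Hence (A2) holds up to time $t_0$, and (A1) and (A3) hold by continuity.

\emph{Step 4: $d(t_0)=\sigma$.} Suppose instead that $d(t_0)>\sigma$. Cover $\Omega(t_0)\cap\{\Re\xi\ge\sigma/4\}$ by finitely many small discs, and apply Lemma~\ref{lem:diagonal} on each with $t_1=t_0$. By uniqueness, the local solutions agree with each other and with the solution of Step 1. So $f$ and $g$ remain holomorphic in a fixed neighborhood of $\Omega(t_0)$ for a short time after $t_0$.

The implicit function theorem continues $\zeta$. By Theorem~\ref{thm:apriori}(a) and (c), all the inequalities in (A1) and (A3) hold at $t_0$ with room to spare, so they persist by compactness. This contradicts the definition of $t_0$. We take $T_\sigma=t_0$.
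\end{proof}

\end{document}
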